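\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\epsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

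\title[Exponential mixing for nonuniformly hyperbolic flows]{Exponential mixing for nonuniformly hyperbolic flows and higher-dimensional Lorenz attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove exponential decay of correlations for smooth nonuniformly hyperbolic flows with exponential tails, in any dimension, provided that the temporal distortion function has finite order and the measure is not confined to hypersurfaces of unstable manifolds. No regularity of the invariant foliations is assumed. We deduce that a smooth sectional-hyperbolic attractor with center-unstable dimension at least three is exponentially mixing if and only if it is not jointly integrable, and we show that an equilibrium with dense invariant manifolds excludes integrability. The time-$1$ maps of these exponentially mixing flows satisfy a vector-valued Almost Sure Invariance Principle.
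\end{abstract}

\maketitle

\section{Introduction}

A chaotic flow cannot be predicted orbit by orbit, but one can ask how quickly it forgets its initial state. Let $Z_t$ be the flow of a $C^\infty$ vector field $G$ on a compact Riemannian manifold $\cM$. An invariant probability measure $\mu$ is \emph{physical} if it describes the time averages of a set of points of positive volume. It is \emph{exponentially mixing} if for each $\alpha>0$ there are $C,c>0$ such that
\[
\Big|\int v\;w\circ Z_t\,d\mu-\int v\,d\mu\int w\,d\mu\Big|\le Ce^{-ct}\|v\|_{C^\alpha}\|w\|_{C^\alpha}
\]
for all $v,w\in C^\alpha(\cM)$ and $t>0$.

For mixing maps, Young~\cite{Y98} showed that a hyperbolic inducing scheme with exponential tails is enough. For flows it is not~\cite{Ru}, and one must study the temporal distortion function, which measures the failure of the strong stable and unstable manifolds to integrate jointly. If the range of this function has positive dimension, then correlations decay superpolynomially~\cite{D2,Me,BBM}. Li \& Liu~\cite{LL} recently obtained this rate for equilibrium states of typical flows with singularities. Exponential rates have required more structure, such as a $C^1$ stable foliation~\cite{D1,AGY,AM16,BW} or a contact form~\cite{Li}. The main exception is the work of Tsujii~\cite{Ts} and Tsujii \& Zhang~\cite{TZ} on Anosov flows in dimension three.

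The Lorenz attractor~\cite{Lo,Tu} has been the test case for this theory. It is mixing~\cite{LMP}, superpolynomially mixing~\cite{AMV} and exponentially mixing~\cite{AM16}; see also~\cite{AV}. The results on rates use the smoothness of its stable foliation. Without smoothness, superpolynomial decay holds for an open and dense set of attractors with two-dimensional center-unstable bundle~\cite{AM19}.

The higher-dimensional analogues are the \emph{sectional-hyperbolic attractors}~\cite{MM}. These are transitive attracting sets $\Lambda$, with hyperbolic equilibria, that have a dominated splitting $E^s\oplus E^{cu}$ in which $E^s$ is uniformly contracted and the area of every plane in $E^{cu}$ is uniformly expanded. Examples with equilibria and arbitrary $\dim E^{cu}$ were found by Bonatti, Pumari\~no \& Viana~\cite{BPV}. There is a unique physical measure~\cite{LY,Ar}. Ara\'ujo, Melbourne \& Varandas~\cite[Conjecture~2]{AMV} conjectured that it mixes superpolynomially and that the time-$1$ map satisfies the usual limit laws. When $\dim E^{cu}\ge3$, even the quotient of a Poincar\'e map by its stable foliation is in general only H\"older, and the statistical properties were left open in~\cite{AM19,BM}.

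\subsection{Statement of results}

Our first result is a counterpart for flows of Young's theorem. Its terms are defined in Section~\ref{sec:model}. A \emph{hyperbolic model} is a smooth inducing scheme carrying a Gibbs measure with exponential tails. It is \emph{nondegenerate} if the measure is not confined to hypersurfaces of unstable manifolds. The temporal distortion function has \emph{finite order} if it decays at most exponentially on the cylinders of some finite subsystem.

\begin{maintheorem}\label{thm:A}
Suppose that $(Z_t,\mu)$ has a nondegenerate hyperbolic model whose temporal distortion function has finite order. Then $\mu$ is exponentially mixing.
\end{maintheorem}

\begin{remark}
The measure need not be physical, and there is no bunching condition. Finite order follows from the dimension criterion used in~\cite{Me,AMV} for superpolynomial decay; see Remark~\ref{rmk:dim}. So in this setting that criterion already gives exponential decay.
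\end{remark}

Now let $\mu$ be the physical measure of a sectional-hyperbolic attractor $\Lambda$. Almost every $x$ has a Pesin strong unstable manifold, whose flow saturation $W^{cu}(x)$ is tangent to $E^{cu}$. We call $\Lambda$ \emph{jointly integrable} if, for all $x,x'$ in some set of full measure, the local strong stable holonomies from $W^{cu}(x)$ to $W^{cu}(x')$ carry pieces of strong unstable leaves into strong unstable leaves.

\begin{maintheorem}\label{thm:B}
Let $\Lambda$ be a sectional-hyperbolic attractor of a $C^\infty$ vector field, with $\dim E^{cu}\ge3$. Its physical measure is exponentially mixing if and only if $\Lambda$ is not jointly integrable.
\end{maintheorem}

Constant suspensions of hyperbolic attractors show that the integrable case occurs. It is excluded by an equilibrium that takes part in the dynamics. We call an equilibrium $z_*\in\Lambda$ \emph{linked} if, for almost every $x$, the manifold $W^s(z_*)$ meets $W^{cu}(x)$, and $W^u(z_*)\setminus\{z_*\}$ meets a strong stable leaf through $W^{cu}(x)$.

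\begin{maintheorem}\label{thm:C}
If the attractor in Theorem~\ref{thm:B} contains a linked equilibrium, then its physical measure is exponentially mixing. This applies whenever $W^s(z_*)\cap\Lambda$ and $W^u(z_*)$ are dense in $\Lambda$ for some equilibrium $z_*$.
\end{maintheorem}

Finally, we obtain the Almost Sure Invariance Principle (ASIP), and hence the Central Limit Theorem, for time-$1$ maps.

\begin{maintheorem}\label{thm:D}
Let $\mu$ be as in Theorem~\ref{thm:A}, or as in the nonintegrable case of Theorem~\ref{thm:B}. Let $v:\cM\to\R^N$ be H\"older with mean zero, and let $\lambda>\frac14$. On a richer probability space there are iid centered Gaussian vectors $X_j$ such that
\[
\sum_{j<n}v\circ Z_j=\sum_{j<n}X_j+o(n^\lambda)\quad a.e.
\]
\end{maintheorem}

\begin{remark}
Theorem~\ref{thm:B} does not cover $\dim E^{cu}=2$. We construct a nondegenerate model in that case too, but our proof that nonintegrability implies finite order needs one more dimension.
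\end{remark}

\subsection{Comments and organization of the paper}

Dolgopyat's method~\cite{D1} produces cancellation at frequency $b$ on rectangles where the temporal distortion is comparable to $1/|b|$. A H\"older function can skip this scale altogether. Section~\ref{sec:D}, which is the core of the paper, shows that this does not happen for smooth flows. The idea of expanding the temporal distortion in jets of stable manifolds comes from the templates of~\cite{Ts,TZ}. In place of their normal forms, we use a maximal family of smooth linear relations among these jets, together with pigeonhole arguments along typical orbits.

Theorem~\ref{thm:A} is proved in Section~\ref{sec:decay}, by an induction on trees modelled on that of Dyatlov \& Jin~\cite{DJ}. Section~\ref{sec:SH} constructs models for sectional-hyperbolic attractors. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Section~\ref{sec:SHmix} and Theorem~\ref{thm:D} in Section~\ref{sec:ASIP}.

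Nondegeneracy enters only through Lemma~\ref{lem:compact}, and we expect that it can be avoided.

\begin{conjecture}
Theorem~\ref{thm:A} holds without the nondegeneracy hypothesis.
\end{conjecture}

\subsection*{Notation}
The positive constants $C,c$ may change at each occurrence. We write $\|\cdot\|_k$ for the $C^k$ norm and $j^k$ for the $k$-jet.

\section{Geometric aspects of nonuniformly hyperbolic flows}\label{sec:model}

\subsection{Hyperbolic models}

Consider a strongly connected directed graph with finitely many vertices, called \emph{states}, and countably many edges, called \emph{letters}. Words $\bw$, pasts $x^-=\cdots x_{-1}x_0$ and futures $x^+=x_1x_2\cdots$ are paths in this graph. Whenever they are combined, their states are assumed to match. We write $|\bw|$ for the length, $[\bw]$ for the cylinder and $\sigma$ for the shift.

Each state $p$ has a smooth cross-section $\Sigma_p$, identified with a product $B^u\times B^s$ of closed unit balls. Each letter $a$ from $p$ to $p'$ has a smooth map $(U_a,S_a,R_a):B^s\times B^u\to B^u\times B^s\times\R$ such that
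\[
F_a(U_a(s,u),s):=Z_{R_a(s,u)}(U_a(s,u),s)=(u,S_a(s,u))
\]
is a diffeomorphism from a subset of $\Sigma_p$ to a subset of $\Sigma_{p'}$. The domains of different letters may overlap. Put $T_a=R_a(0,0)$, and let $T(\bw)$ be the sum of $T_a$ over the letters of $\bw$. We assume the following, uniformly in $a$.
\begin{description}
\item[(H1)] $T_a\ge2$ and $|U_a|,|S_a|\le\frac12$. The first derivatives of $U_a,S_a,R_a$ have norm at most $10^{-3}$, and those of each higher order are bounded.
\item[(H2)] The singular values of $\partial_uU_a$ and $\partial_sS_a$ lie in $[e^{-CT_a},e^{-cT_a}]$.
\item[(H3)] The maps $(s,u)\mapsto Z_t(U_a(s,u),s)$, $0\le t\le T_a$, are uniformly Lipschitz.
\item[(H4)] Each set $\{a:T_a\le t\}$ is finite, and $\nu$ is a shift-invariant Gibbs measure with $\sum_a\nu[a]e^{cT_a}<\infty$.
\end{description}
Gibbs means that the conditional probability $g(a|x^+)$ of an admissible letter $a$ preceding $x^+$ is positive, and that $|\log g(a|x^+)-\log g(a|y^+)|\le C\theta^n$ when $x^+,y^+$ share their first $n\ge0$ letters. Here $\theta\in[\frac12,1)$ is fixed. In particular $g(\bv|x^+)\asymp\nu[\bv]$ and $\nu[\bv\bw]\asymp\nu[\bv]\nu[\bw]$.

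\subsection{Stable and unstable graphs}

Given a word $\bw=w_1\cdots w_n$ and $(s_0,u_n)$, the equations $(u_{j-1},s_j)=(U_{w_j},S_{w_j})(s_{j-1},u_j)$ form a uniformly smooth contraction in the supremum norm. So their solution has bounded derivatives of every order in $(s_0,u_n)$. At position $j$, the first derivatives in $s_0$ and $u_n$ are $O(100^{-j})$ and $O(100^{j-n})$. By interpolation, higher derivatives also decay exponentially away from the ends. Hence the composition $F_\bw$ is described by maps $U_\bw,S_\bw,R_\bw$ whose derivatives are bounded independently of $\bw$. Define
\begin{align*}
\gamma_{x^-}(u)=(\phi,\tau)(u)&=\lim\big(S_\bw(0,u),R_\bw(0,u)-R_\bw(0,0)\big),&&\bw=x_{-n}\cdots x_0,\\
\eta_{x^+}(s)=(\psi,\rho)(s)&=\lim\big(U_\bw(s,0),R_\bw(s,0)-R_\bw(0,0)\big),&&\bw=x_1\cdots x_n .
\end{align*}
The points $Z_{-\tau(u)}(u,\phi(u))$ form a strong unstable disk, and the points $Z_{\rho(s)}(\psi(s),s)$ form a strong stable disk.

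Let $\Gamma$ be the closure of the set of all $\gamma_{x^-}$, which is compact in $C^\infty$. For $\gamma\in\Gamma$, define $\gamma\bw\in\Gamma$ by applying $F_\bw$ to the graph of $\phi$ and replacing $\tau$ by $\tau+R_\bw$, normalized to vanish at $0$. Then
\begin{equation}\label{eq:contract}
\|\gamma\bw-\gamma'\bw\|_k+\|\eta_{\bw x^+}-\eta_{\bw y^+}\|_k\le C_k2^{-|\bw|}.
\end{equation}
The pseudometrics $d_k(x^+,y^+)=\|\eta_{x^+}-\eta_{y^+}\|_k$ are totally bounded. We define $d_k$ on pasts in the same way.

The graphs of $\gamma$ and $\eta_{x^+}$ meet at one point $(u,s)$. We write $u=u(\gamma,x^+)$ and
\[
\Psi(\gamma,x^+)=\tau(u)+\rho(s),
\]
and often abbreviate $\gamma_{x^-}$ to $x^-$.

\subsection{Suspension flow}

For $x=x^-x^+$, let $P(x)=(u,s)$ be the intersection point and put $\pi(x,r)=Z_{r+\rho(s)}P(x)$. Along the stable graph of $ax^+$, the quantity
\[
\bar R(ax^+)=R_a(s_0,u_1)+\rho_{x^+}(s_1)-\rho_{ax^+}(s_0)
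\]
is constant and lies within $1$ of $T_a$. Thus $\pi$ is a semiconjugacy from the suspension flow $\Phi_t$ of $\sigma$ with roof $\bar R$ to $Z_t$. If $\pi$ sends the suspension of $\nu$ to $\mu$, we call the above data a \emph{hyperbolic model} for $(Z_t,\mu)$. Writing $\bar R_n$ for Birkhoff sums, we have
\begin{equation}\label{eq:roof}
\Psi(\gamma\bw,x^+)=\Psi(\gamma,\bw x^+)+\bar R_{|\bw|}(\bw x^+)+\mathrm{const}(\gamma,\bw).
\end{equation}

The \emph{temporal distortion function} is
\[
D(x^-,y^-;x^+,y^+)=\Psi(x^-,x^+)-\Psi(x^-,y^+)-\Psi(y^-,x^+)+\Psi(y^-,y^+).
\]
By~\eqref{eq:roof}, $D(x^-\bw,y^-\bw;x^+,y^+)=D(x^-,y^-;\bw x^+,\bw y^+)$. Let $\omega(\bw)$ be the supremum of the modulus of this expression. Then $\omega(\bw)\le C2^{-|\bw|}$, and $\omega$ does not increase when $\bw$ is extended on either side.

\begin{definition}
The model is \emph{nondegenerate} if no set $\{u(\gamma,x^+):x^+\in[\bw]\}$, $\gamma\in\Gamma$, lies in an embedded $C^1$ hypersurface of $B^u$. The function $D$ has \emph{finite order} if there are $K_0$ and a finite set of letters $\cA_0$ such that $\max_{\bw\in\cA_0^n}\omega(\bw)\ge e^{-K_0n}$ for all large $n$.
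\end{definition}

\begin{remark}\label{rmk:dim}
Nondegeneracy holds if the sets in question have positive volume or are somewhere dense. It also holds if $\dim B^u=1$ and every cylinder contains two disjoint stable graphs.

The values of $D$ on sequences in $\cA_0$ are covered by $|\cA_0|^{4n}$ intervals of length $8\max_{\cA_0^n}\omega$. So $D$ has finite order if these values form a set of positive lower box dimension.
\end{remark}

\subsection{Typical words}

We call $x_1\cdots x_n$ \emph{$q$-typical} if
\begin{equation}\label{eq:typ}
\sum_j(T_{x_j}-t)^+\le C_*e^{-c_*t}n\qquad\text{for }t=0,1,\dots,q.
\end{equation}
Here $c_*$ is the exponent in (H4) and $C_*$ is large. Given the previous letters, the expectation of $e^{c_*(T_{x_j}-t)^+}$ is at most $1+Ce^{-c_*t}$. By Markov's inequality, for each $q$ the words that are not $q$-typical have exponentially small measure.

Concatenations of $q$-typical words are $q$-typical. We enlarge $\cA_0$ so that it connects all states, and then $C_*$ so that all words in $\cA_0$ are $q$-typical for every $q$.

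\section{Temporal distortion function}\label{sec:D}

In this section and the next we assume the hypotheses of Theorem~\ref{thm:A}. For a function of the future, put $\bw^*f(x^+)=f(\bw x^+)$. A \emph{row} is a function $f=D(x^-,y^-;\,\cdot\,,y^+)$. Then $\bw^*f$ is a row plus a bounded constant. When a word $x_1\cdots x_n$ is given, we write
\[
f_j=(x_1\cdots x_j)^*f,\qquad |f|_j=\sup|f_j|.
\]

\subsection{Jets of stable graphs}

Let $\gamma=(\phi,\tau)\in\Gamma$, $\eta_{x^+}=(\psi,\rho)$ and $u=u(\gamma,x^+)$. Parametrize the stable graph by $z=s-\phi(\psi(s))$ and put
\[
\alpha(z)=\psi(s)-u,\qquad\beta(z)=\tau(\psi(s))+\rho(s)-\Psi(\gamma,x^+).
\]
Both vanish at $z=0$. Give their Taylor coefficients of order $i$ weight $i$. Fix $m$, and let $E$ be the finite-dimensional space of polynomials of weight at most $m$ in these coefficients, regarded as indeterminates. Evaluation at the actual coefficients is a functional $e(\gamma,x^+)\in E^*$, which is nonzero, bounded and continuous in $\gamma$. For a section $\xi:B^u\to E$, let
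\[
\langle\xi\rangle_\gamma(x^+)=e(\gamma,x^+)\big(\xi(u(\gamma,x^+))\big).
\]
Let $\Theta_\bw:B^u\to B^u$ represent $F_\bw^{-1}$ from the graph of $\gamma\bw$ to that of $\gamma$. Then $\|D\Theta_\bw\|\le100^{-|\bw|}$.

\begin{lemma}\label{lem:jets}
(a) There are maps $A_\bw:B^u\to GL(E)$, depending on $\gamma$, such that $\bw^*\xi=A_\bw\cdot\xi\circ\Theta_\bw$ satisfies $\langle\bw^*\xi\rangle_{\gamma\bw}=\bw^*\langle\xi\rangle_\gamma$ and $(\bv\bw)^*=\bw^*\bv^*$. The maps $A_\bw,\Theta_\bw$ are uniformly bounded in every $C^k$, and $\|A_\bw^{-1}\|,\|(D\Theta_\bw)^{-1}\|\le e^{CT(\bw)}$.

(b) For $\gamma,\gamma'\in\Gamma$ there is a section $\xi$, uniformly bounded in every $C^k$, with
\[
|\Psi(\gamma',\cdot)-\Psi(\gamma,\cdot)-\langle\xi\rangle_\gamma|\le C\|\gamma'-\gamma\|_{m+1}^{m+1}.
\]
\end{lemma}

\begin{proof}
(a) Use the coordinates $(u,z)=(u,s-\phi(u))$ adapted to $\gamma$ and to $\gamma\bw$. Then $F_\bw$ reads $u_0=\tilde U(z_0,u_1)$, $z_1=\tilde S(z_0,u_1)$. Let $\tilde R=R_\bw+\tau_\gamma(u_0)-\tau_{\gamma\bw}(u_1)$, minus its constant value on $z_0=0$. These maps have bounded derivatives, and $\tilde S,\tilde R$ vanish on $z_0=0$. A stable graph $(\alpha_1,\beta_1)$ at $u$ pulls back to $(\alpha_0,\beta_0)$, where, with $u_1=u+\alpha_1(z_1)$,
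\[
z_1=\tilde S(z_0,u_1),\quad\alpha_0=\tilde U(z_0,u_1)-\tilde U(0,u),\quad\beta_0=\beta_1(z_1)+\tilde R(z_0,u_1).
\]
Solve in formal power series in $z_0$. By induction, the coefficient of order $i$ is a polynomial of weight at most $i-1$ for $z_1$, and at most $i$ for $\alpha_0,\beta_0$. Substitution therefore defines a linear map $A_\bw(u)$ of $E$ with the stated properties.

On $z_0=0$, the Jacobian of $(\tilde U,\tilde S)$ is block triangular, and by (H2) its inverse has norm at most $e^{CT(\bw)}$. Exchanging the indices $0$ and $1$ gives the inverse substitution and its bound.

(b) Write $\gamma'-\gamma=(\dot\phi,\dot\tau)$. The difference of the two values of $\Psi$ is the value at $\lambda=1$ of
\[
\lambda\dot\tau(u+\alpha(z))+\beta(z),\qquad\text{where } z=\lambda\dot\phi(u+\alpha(z)).
\]
The coefficient of $\lambda^i$ has weight at most $i$ and is polynomial in the derivatives of $\dot\phi,\dot\tau$ at $u$. Let $\xi(u)$ be the sum of the coefficients with $i\le m$, and apply Taylor's theorem.
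\end{proof}

\begin{corollary}\label{cor:rank}
Given $\delta,A>0$, there is $m$ with the following property. Let $n$ be large, $x_1\cdots x_n$ a word, $\gamma\in\Gamma$, $\gamma_j=\gamma x_1\cdots x_j$ and $n_1=\lfloor\delta n/2\rfloor$. For every row $f$ there is an $E$-valued polynomial $\xi$ of degree at most $m$, with uniformly bounded coefficients, such that $\xi_j=(x_{n_1+1}\cdots x_j)^*\xi$ satisfies
\[
|f_j-\langle\xi_j\rangle_{\gamma_j}|\le e^{-An}\qquad\text{for }\delta n\le j\le n.
\]
\end{corollary}

\begin{proof}
By~\eqref{eq:contract} and Lemma~\ref{lem:jets}(b), $f_{n_1}$ is represented by a section over $\gamma_{n_1}$ with error $O(2^{-mn_1})$. For $j\ge2n_1$, only the values of this section on a set of diameter $O(2^{-n_1})$ matter. Replace it by its Taylor polynomial at a point of that set, and take $m$ large.
\end{proof}

\subsection{Two pigeonhole lemmas}

\begin{lemma}\label{lem:vol}
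Let $|\cdot|_j$, $j_*\le j\le n$, be seminorms on $\R^N$ with $|\cdot|_j\le C|\cdot|$ and $|\cdot|_j\le C|\cdot|_{j-1}$. Let $\eps_0=e^{-An}$. There are $g_j\ge0$ with $\sum g_j\le Kn$, where $K=K(N,C,A)$, such that
\[
|\xi|_{j-1}+\eps_0\le e^{g_j}(|\xi|_j+\eps_0)\qquad\text{whenever }|\xi|\le C.
\]
\end{lemma}

\begin{proof}
Let $B_j$ be the unit ball of $|\cdot|_j+\eps_0|\cdot|$, and let $g_j'\ge0$ be least with $B_j\subset e^{g'_j}B_{j-1}$. Since $B_{j-1}\subset CB_j$, convexity gives $\operatorname{vol}B_j\ge ce^{g_j'}\operatorname{vol}B_{j-1}$. These volumes lie between $c$ and $C\eps_0^{-N}$, so $\sum g_j'=O(n)$. Take $g_j=g_j'+C$.
\end{proof}

\begin{lemma}\label{lem:queue}
Given $K,\eps>0$, there is $\kappa>0$ such that for any constants $C_1$ and $(C_a)$ there are $q,M$ with the following property. Suppose that $x_1\cdots x_n$ is $q$-typical, and that $g_j,r_j\ge0$ satisfy $\sum g_j\le Kn$, $r_{j_*}\le e^{Kn}$ and
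\[
r_j\le\min\big\{\kappa e^{g_j}r_{j-1}+C_{x_j},\;e^{g_j+C_1T_{x_j}}r_{j-1}\big\},\qquad j_*<j\le n.
\]
Then $r_j\le M$ for all but $\eps n$ of these $j$.
\end{lemma}

\begin{proof}
Call $j$ long if $T_{x_j}>t$. For $t$ and $q$ large, \eqref{eq:typ} shows that at most $\eps n/2$ indices are long and that $C_1\sum_{\rm long}T_{x_j}\le n$. Let $M=2\max_{T_a\le t}C_a$ and $y_j=\log^+(r_j/M)$. Then $y_j-y_{j-1}$ is at most $g_j+C_1T_{x_j}$ if $j$ is long, and at most $g_j$ otherwise. If $j$ is not long and $y_j>0$, it is at most $g_j+\log(2\kappa)$. Summing, the last case occurs at most $(2K+1)n/|\log2\kappa|$ times.
\end{proof}

\subsection{Equicontinuity at most scales}

The next lemma adapts the anisotropic spaces of Baladi \& Tsujii~\cite{BT}. It applies because $\Psi$ is a bilinear pairing of currents.

\begin{lemma}\label{lem:LY}
For every $\kappa>0$ there are $k$ and, for each state, a Banach space $\cB$ of functions of the future such that:
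\begin{itemize}
\item[(a)] the rows and the constant $1$ form a bounded subset of $\cB$;
\item[(b)] $\sup|f|+\Lip_{d_k}f\le C\|f\|_\cB$;
\item[(c)] $\|a^*f\|_\cB\le e^{C_1T_a}\|f\|_\cB$ and $\|a^*f\|_\cB\le\kappa\|f\|_\cB+C_a\sup|a^*f|$ for each letter $a$.
\end{itemize}
\end{lemma}

\begin{proof}
Write frequencies as $\zeta=(\zeta^u,\zeta^s)$, with $|\zeta|=\max\{|\zeta^u|,|\zeta^s|\}$. Let $\Omega_0=\{|\zeta|\le1\}$. For $l\ge1$, divide $\{2^{l-1}<|\zeta|\le2^l\}$ into the part $\Omega_l$ where $|\zeta^u|\ge|\zeta^s|$ and the rest $\Omega_{-l}$. For $N$ large, let $\cH$ be the Hilbert space of pairs $h=(h_0,h_1)$ of distributional forms of degree $\dim B^s$ with
\[
\|h\|^2=\sum_{l\in\mathbb Z}4^{Nl}\|\hat h\|^2_{L^2(\Omega_l)}<\infty.
\]
Let $\chi$ be a cutoff supported in the open unit ball and equal to $1$ on the ball of radius $\frac34$. Put
\[
f_h(x^+)=\int_{\operatorname{graph}\psi}\chi(s)(h_1+\rho h_0),\qquad(\psi,\rho)=\eta_{x^+}.
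\]
The Fourier transform of a smooth compactly supported density on a stable graph is bounded, and decreases rapidly on $|\zeta^s|>|\zeta^u|$. Differentiating with respect to $(\psi,\rho)$ costs one power of $|\zeta|$. So $\sup|f_h|+\Lip_{d_k}f_h\le C\|h\|$ for some $k=k(N)$. Let $\cH_0$ be the closed subspace on which $\int\chi h_0$ vanishes over every stable graph. Set $\cB=\{f_h:h\in\cH_0\}$ with the quotient norm. This gives (b).

For $\gamma=(\phi,\tau)\in\Gamma$, let $[\gamma]$ be the current of integration on the graph of $\phi$, multiplied by $\chi(u)$. Its Fourier transform is bounded and decreases rapidly on $|\zeta^u|\ge|\zeta^s|$. Hence $h=([\gamma],\tau[\gamma])$ is bounded in $\cH$, and $f_h=\Psi(\gamma,\cdot)$ since the intersection number is $1$. Differences of such pairs lie in $\cH_0$, as does $(0,[\gamma])$. This gives (a).

For (c), define
\[
\cL h=\pm(F_a)_*\big[\chi(s_0)\chi(u_1)\big(h_0,\,h_1+(R_a-T_a)h_0\big)\big],
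\]
with the sign of $\det\partial_sS_a$. By change of variables, once $\cL$ is known to be bounded on $\cH$, it preserves $\cH_0$ and $f_{\cL h}=a^*f_h$ there. Its $L^2$ norm is at most $e^{CT_a}$. In Fourier variables its kernel is
\[
\int\exp i\{\zeta_0\cdot(U_a,s)-\zeta_1\cdot(u,S_a)\}\,\mathsf A(s,u)\,ds\,du,
\]
where the matrix $\mathsf A$ is compactly supported and uniformly smooth.

Let $\lambda=\min\{10^{-3},e^{-cT_a}\}$ and choose $p\in\mathbb N$ with $2\lambda\le2^{-p}<4\lambda$. Take $\zeta_0\in\Omega_l$ and $\zeta_1\in\Omega_{l'}$. If $l'>0$, the $u$-gradient of the phase has norm at least $0.99|\zeta_1|-\lambda|\zeta_0|$. If $l<0$, its $s$-gradient has norm at least $0.99|\zeta_0|-\lambda|\zeta_1|$. When $l'>l-p$ and $\ell=\max\{|l|,|l'|\}>p$, one of these bounds applies and is at least $c\lambda2^\ell$. Integrating by parts, the kernel is $O(\lambda^{-2j}2^{-j\ell})$ for every $j$ on all blocks with $l'>l-p$. These blocks sum to a compact operator on $\cH$ of norm at most $e^{CT_a}$. The blocks with $l'\le l-p$ sum to an operator of norm at most $2(4\lambda)^Ne^{CT_a}$, where this last $C$ does not depend on $N$. For $N$ large, this is below $\kappa/10$ for every $a$.

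The first inequality in (c) follows. Moreover $a^*$ maps the unit ball of $\cB$ into finitely many sets of diameter $\kappa/2$. If the second inequality failed, one of these sets would contain functions of norm greater than $\kappa$ tending uniformly to $0$. This is impossible: $\cB$ is reflexive, so its closed balls are closed under pointwise limits.
\end{proof}

\begin{proposition}\label{prop:equi}
Given $\delta,A,\eps>0$ there are $q,M,k$ such that the following holds for every $q$-typical word of large length $n$. For all but $\eps n$ indices $j\in[\delta n,n]$, every row satisfies
\[
|f|_{j-1}+\Lip_{d_k}f_j\le M(|f|_j+e^{-An}).
\]
The same holds with past and future exchanged.
\end{proposition}

\begin{proof}
Let $\eps_0=e^{-An}$. Corollary~\ref{cor:rank} and Lemma~\ref{lem:vol} give $g_j$ with $\sum g_j\le Kn$ and $|f|_{j-1}+\eps_0\le e^{g_j}(|f|_j+\eps_0)$ for all rows. At most $\eps n/3$ of the $g_j$ exceed $3K/\eps$. By Lemma~\ref{lem:LY}, we can apply Lemma~\ref{lem:queue} to $r_j=\sup_f\|f_j\|_\cB/(|f|_j+\eps_0)$. We have used only (H1), (H2), the finiteness in (H4) and~\eqref{eq:typ}, all of which are symmetric under time reversal.
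\end{proof}

\subsection{Smooth relations}

Proposition~\ref{prop:equi} still allows almost all of the decay of $|f|_j$ to occur in a few large jumps. To exclude this, we compare $f$ with smooth objects.

Fix $m$. The operators $\bw^*$ act on sections of $\bigwedge^rE$. Write $\iota\zeta(x^+)$ for the contraction of $\zeta(u(\gamma,x^+))$ with $e(\gamma,x^+)$. A \emph{relation of rank $r$} over $\gamma\in\Gamma$ is a nowhere vanishing section $\Xi$ of $\bigwedge^rE$ with $\iota\Xi=0$. The constant $1$ is a relation of rank $0$. If $\Xi$ is a relation over $\gamma$, then $\bw^*\Xi$ is one over $\gamma\bw$, and
\begin{equation}\label{eq:key}
\iota(\xi\wedge\Xi)=\langle\xi\rangle_\gamma\,\Xi .
\end{equation}
The largest rank of a $C^l$ relation, over all $\gamma\in\Gamma$, is nonincreasing in $l$. So it has a constant value $r$ for $l\ge l_0$.

Let $k\ge2$ and $l>\max\{2k,l_0\}$. Call a nonzero section $\zeta$ \emph{$(k,l,M)$-regular} if
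\[
\|\zeta\|_l\le M\inf_{u\in B^u}|j^k\zeta(u)|.
\]

\begin{lemma}\label{lem:compact}
Let $\zeta$ be $(k,l,M)$-regular over $\gamma\in\Gamma$. There are positive constants $c_1$ and $c_\bw$ depending on $k,l,M$, and $C_0$ depending on none of these, all independent of $\zeta$ and $\gamma$, such that:
\begin{itemize}
\item[(a)] $\|\bw^*\zeta\|_0\ge c_1e^{-C_0kT(\bw)}\|\zeta\|_0$ for every word $\bw$;
\item[(b)] $\sup_{x^+\in[\bw]}|\zeta(u(\gamma,x^+))|\ge c_\bw\|\zeta\|_0$ for every word $\bw$;
\item[(c)] if $\zeta$ has degree $r+1$, then $\sup|\iota\zeta|\ge c_1\|\zeta\|_0$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Differentiating $\zeta=(A_\bw^{-1}\bw^*\zeta)\circ\Theta_\bw^{-1}$ gives, for any section,
\begin{equation}\label{eq:jet}
|j^k(\bw^*\zeta)(u)|\ge c(k)\,e^{-CkT(\bw)}|j^k\zeta(\Theta_\bw u)|,
\end{equation}
with $C$ independent of $k$. Combine this with the interpolation inequality $\|\bw^*\zeta\|_k^2\le C_k\|\bw^*\zeta\|_0\|\bw^*\zeta\|_{2k}$ and with $\|\bw^*\zeta\|_{2k}\le C_k\|\zeta\|_l$.

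(b) Otherwise, normalizing and passing to a limit, we find $\gamma\in\Gamma$ and a $C^{l-1}$ section whose $k$-jet vanishes nowhere but which vanishes on $X=\{u(\gamma,x^+):x^+\in[\bw]\}$. Let $i\in[1,k]$ be the least order of a derivative that does not vanish on all of $X$. Some scalar derivative of order $i-1$ vanishes on $X$ and has nonzero gradient at a point of $X$. So a subcylinder lies in a $C^1$ hypersurface, contradicting nondegeneracy.

(c) Otherwise we find a limit section $\zeta$ of degree $r+1$ with nowhere vanishing $k$-jet and $\iota\zeta=0$. By the argument for (b), it is nonzero at some $u(\gamma,x^+)$, and hence on $\Theta_\bw B^u$ for a long prefix $\bw$ of $x^+$. Then $\bw^*\zeta$ is a $C^{l-1}$ relation of rank $r+1$, which is impossible.
\end{proof}

\subsection{Absence of large jumps}

\begin{proposition}\label{prop:jumps}
Given $\delta\in(0,\frac14)$ and $A,\eps>0$, there are $q,M$ such that the following holds for every $q$-typical word of large length $n$. There are indices $j_0<\dots<j_P\le n$ with $j_0\le\delta n$ and $j_P\ge n/2$, and numbers $e_t\ge0$ with $\sum e_t\le\eps n$, such that every row satisfies
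\[
|f|_{j_t}\le e^{M+e_t}\big(|f|_{j_{t+1}}+e^{-An}\big),\qquad0\le t<P.
\]
\end{proposition}

\begin{proof}
Apply Corollary~\ref{cor:rank} with $\delta/2$, which fixes $m$, and consider $j\in[\delta n/2,n]$. For a large $l$ to be chosen, take $\gamma$ at the initial state carrying a $C^l$ relation $\Xi$ of rank $r$ with $\|\Xi\|_0=1$. This is possible since the graph of the model is strongly connected. Put
\[
\Xi_j=(x_1\cdots x_j)^*\Xi,\qquad\zeta_j=\xi_j\wedge\Xi_j,
\]
where $\xi$ represents the row $f$. For large $n$ we have $\inf|\Xi_j|\ge e^{-C_2n}$, with $C_2$ independent of $l$. Let $\eps_0=e^{-An}$ and $\eps_1=\eps_0e^{-C_2n}$. Write $Y_j$ for any one of the sequences $\zeta_j$ or $\Xi_j$. By Lemma~\ref{lem:vol}, there are $g_j$ with
\[
\|Y_{j-1}\|_0+\eps_1\le e^{g_j}(\|Y_j\|_0+\eps_1),\qquad\sum g_j\le Kn,
\]
for all these sequences at once, where $K$ is independent of $l$.

\smallskip\noindent\emph{Step 1: choice of constants.}
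Let $\eps'>0$ be small. Choose $k_*$ with $\sum_{k=2}^{k_*}\eps'/(k\log k)>K$, and put $\eps''=\eps'/(k_*\log k_*)$. The top order term in the chain rule, and interpolation for the other terms, give
\[
\|a^*Y\|_l\le C2^{-l}\|Y\|_l+C_{a,l}\|a^*Y\|_0,
\]
with $C$ independent of $l$. Also $\|a^*Y\|_l\le C_l\|Y\|_l$. By Lemma~\ref{lem:queue} we can choose $l>\max\{2k_*,l_0\}$ and $M_1$ so that, for all but $\eps''n$ indices $j$ and all $Y$,
\begin{equation}\label{eq:bern}
\|Y_j\|_l\le M_1(\|Y_j\|_0+\eps_1).
\end{equation}
Next choose $L$ large compared with $M_1$ and $k_*$. Let $N_k$ be the number of $j$ with $g_{j-L+1}+\dots+g_j>kL$. Then $\sum_kN_k\le Kn$, so some $k\in[2,k_*]$ has $N_k\le\eps'n/(k\log k)$. Fix this $k$. Call $j$ \emph{good} if:
\begin{itemize}
\item \eqref{eq:bern} holds at $j-L$, and $g_{j-L+1}+\dots+g_j\le kL$;
\item the letters $x_{j-L+1},\dots,x_{j+1}$ have $T_a\le t_*$;
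\item the conclusion of Proposition~\ref{prop:equi}, with parameters $\delta/2,A,\eps''$, holds at $j$.
\end{itemize}
For $t_*$ and $q$ large, the set $I$ of other indices has $|I|\le5\eps'n/(k\log k)$. Using~\eqref{eq:typ} with $t=\lceil c_*^{-1}\log(k/\eps')\rceil$, we obtain
\begin{equation}\label{eq:bad}
k\sum_{j\in I,\;j<n}T_{x_{j+1}}\le C\eps'\log(1/\eps')\,n.
\end{equation}

\noindent\emph{Step 2: regularity at good indices.}
Let $j$ be good and $\|Y_j\|_0\ge\eps_1$. Then $\|Y_{j-L}\|_l\le2M_1e^{kL}\|Y_j\|_0$. The set $\Theta_{x_{j-L+1}\cdots x_j}B^u$ has diameter at most $e^{-L}$. Taylor's theorem at any point $u$ of it gives
\[
\|Y_j\|_0\le C|j^kY_{j-L}(u)|+Ce^{-(k+1)L}\|Y_{j-L}\|_l .
\]
By the choice of $L$, the last term is at most $\frac12\|Y_j\|_0$. Hence by~\eqref{eq:jet}, $Y_j$ is $(k,l,M_2)$-regular for a constant $M_2$. This applies in particular to $\Xi_j$.

\smallskip\noindent\emph{Step 3: comparison with $f$.}
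Let $j$ be good. By~\eqref{eq:key} and Lemma~\ref{lem:compact}(c),
\begin{equation}\label{eq:low}
\|\zeta_j\|_0\le M_3(|f|_j+\eps_0)\|\Xi_j\|_0 ;
\end{equation}
this is trivial when $\|\zeta_j\|_0<\eps_1$.

Conversely, suppose that $|f|_j\ge C_3\eps_0$ with $C_3$ large. By~\eqref{eq:key} we have $\|\zeta_j\|_0\ge\eps_1$, so $\zeta_j$ is regular. By Proposition~\ref{prop:equi} and total boundedness, $|f_j|\ge\frac12|f|_j$ on some cylinder from a fixed finite list. On that cylinder, Lemma~\ref{lem:compact}(b) gives a point where $|\Xi_j|\ge c\|\Xi_j\|_0$. Evaluating~\eqref{eq:key} there,
\begin{equation}\label{eq:up}
|f|_j\|\Xi_j\|_0\le M_3\|\zeta_j\|_0 .
\end{equation}

Finally let $j_t$ enumerate the good indices, and let $\bw$ be the word between two consecutive ones $j<j'$. We may assume $|f|_j\ge C_3\eps_0$. Combine~\eqref{eq:up} at $j$, Lemma~\ref{lem:compact}(a), the bound $\|\Xi_{j'}\|_0\le C\|\Xi_j\|_0$ and~\eqref{eq:low} at $j'$. This gives
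\[
|f|_j\le M_4e^{C_0kT(\bw)}(|f|_{j'}+\eps_0).
\]
The first letter of $\bw$ contributes at most $C_0k_*t_*$ to the exponent. Let $e_t$ be the contribution of the others. By~\eqref{eq:bad}, $\sum e_t\le\eps n$ if $\eps'$ is small.
\end{proof}

\begin{corollary}\label{cor:lower}
There are $q_1,K_1$ such that $\omega(\bw)\ge e^{-K_1|\bw|}$ for all long $q_1$-typical words.
\end{corollary}

\begin{proof}
Take $q_1$ and an integer $M$ from Proposition~\ref{prop:jumps} with $\delta=\frac1{10}$, $A=K_0+3$ and $\eps=1$. Let $\ell=|\bw|$ and $n=20M\ell$. Choose $\bv\in\cA_0^{n/4}$ with $\omega(\bv)\ge e^{-K_0n}$. Using letters of $\cA_0$, form a $q_1$-typical word of length $n$ that begins with $\bv$ and contains $\bw$ within the next $2\ell$ places.

Take a row with oscillation at least $\frac12\omega(\bv)$ on $[\bv]$ which vanishes at a point of the cylinder of the whole word. At most $3\ell$ steps of the proposition lead from an index before the end of $\bv$ to one after the end of $\bw$. Hence
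\[
\tfrac14e^{-K_0n}\le e^{3M\ell+n}\big(\omega(\bw)+3\ell e^{-An}\big),
\]
and so $\omega(\bw)\ge e^{-An}$.
\end{proof}

\section{Exponential decay of correlations}\label{sec:decay}

\subsection{Rectangles at the critical scale}

Let $b>0$ be large; negative frequencies follow by complex conjugation. Put $n=\lceil A_0\log b\rceil$, where $A_0$ is so large that $\theta^{n/4}\le b^{-4}$. Fix $\delta<\min\{\frac1{10},(5K_1A_0)^{-1}\}$ and put $n_0=\lceil\delta n\rceil$. Given $x$, write $\bv_i=x_{-i+1}\cdots x_0$, $\bw_j=x_1\cdots x_j$ and $\omega(i,j)=\omega(\bv_i\bw_j)$.

We call $(i,j)\in[n_0,n/2]^2$ a \emph{corner} if $\omega(i,j)\le1/b$, while $\omega(i-1,j)$ and $\omega(i,j-1)$ exceed $1/b$. Along the corners of $x$, the index $j$ strictly decreases as $i$ strictly increases. A corner is \emph{$M$-active} if $b\,\omega(i,j)\ge1/M$ and
\[
(y_1^-,y_2^-;y_1^+,y_2^+)\mapsto b\,D(y_1^-\bv_i,y_2^-\bv_i;\bw_jy_1^+,\bw_jy_2^+)
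\]
is $M$-Lipschitz for $d_k$ in each variable. This is a property of $(\bv_i,\bw_j)$ alone.

\begin{proposition}\label{prop:corners}
There are $M,k,c$, independent of $b$, such that outside a set of $\nu$-measure $O(e^{-cn})$ every $x$ has at least $cn$ corners that are $M$-active.
\end{proposition}

\begin{proof}
We may assume that $\bv_n$, $\bw_n$ and $\bv_{3n_0}\bw_{n_0}$ are $q$-typical for a large fixed $q$. We use the results of Section~\ref{sec:D} with $A=1$, noting that $e^{-n}\le b^{-4}$. By Corollary~\ref{cor:lower}, $\omega(3n_0,n_0)>1/b$. So for $n_0<i\le3n_0$, the number $J(i)=\min\{j:\omega(i,j)\le1/b\}$ lies in $(n_0,n/2]$.

Apply Proposition~\ref{prop:equi} to the past, together with~\eqref{eq:contract}. We obtain $L_0$ and at least $n_0$ indices $i\in(n_0,3n_0]$, which we call \emph{contracting}, such that
\[
\omega(i+L_0,j)\le\tfrac1{10}\big(\omega(i,j)+e^{-n}\big)\quad\text{for all }j.
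\]
Now apply Proposition~\ref{prop:jumps} to $\bw_n$ with $\eps=\delta/(2L_0)$, and call its constant $M'$. Let $I_t$ be the interval of those $i\in(n_0,3n_0]$ with $j_t<J(i)\le j_{t+1}$. Using rows with both pasts ending in $\bv_i$ and vanishing at a point of $[\bw_{j_{t+1}}]$, we get
\[
1<b\,\omega(i,j_t)\le4e^{M'+e_t}\qquad\text{for }i\in I_t.
\]
So $I_t$ contains at most $L_0(M'+e_t+3)$ contracting indices. Since $L_0\sum e_t\le n_0/2$, at least $n_0/(2L_0(M'+3))$ of the intervals $I_t$ are nonempty. Each of these, except the first, begins at an index $i$ with $J(i-1)>J(i)$. Then $(i,J(i))$ is a corner.

Thus there are at least $2cn$ corners. Apply Proposition~\ref{prop:equi} again, to both sides, with $\eps=c/2$. Distinct corners share neither coordinate, so at least $cn$ of them avoid both exceptional sets. These are $M$-active for a suitable $M$. The lower bound on $\omega(i,j)$ comes from $\omega(i,j-1)>1/b$ and the term $|f|_{j-1}$ in the proposition.
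\end{proof}

\subsection{Cancellation}

Define $P_z\varphi(x^+)=\sum_ag(a|x^+)e^{-z\bar R(ax^+)}\varphi(ax^+)$. Let $|\varphi|_\theta$ be the Lipschitz constant for the symbolic metric, and put $\|\varphi\|_b=|\varphi|_\infty+|\varphi|_\theta/b$.

\begin{proposition}\label{prop:L1}
There is $c>0$ such that $\int|P_{\mathrm ib}^n\varphi|\,d\nu\le b^{-c}\|\varphi\|_b$ for all large $b$.
\end{proposition}

\begin{proof}
Let $\|\varphi\|_b\le1$. Fix $\bw_{n_0}$ and a future $x_*^+\in[\bw_{n_0}]$. Let $\E$ denote expectation over $\bv_n$ with weights $g(\bv_n|x_*^+)$. For each word $\bv$ choose a past $\hat\bv$ ending in $\bv$. By~\eqref{eq:roof} and the Gibbs property, there are coefficients $|c(\bv_n)|\le1$ such that $P^n_{\mathrm ib}\varphi=H_\emptyset+O(\theta^{n_0}+b^{-1})$ on $[\bw_{n_0}]$, where
\[
H_\bv(x^+)=\E\big[c(\bv_n)e^{-\mathrm ib\Psi(\hat\bv_n,x^+)}\bigm|\bv_n\text{ ends in }\bv\big].
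\]
Below, $\E$ also denotes conditional expectation over further letters of the past. For $\bw$ extending $\bw_{n_0}$, define by downward induction on $|\bv|$
\[
Q(\bv,\bw)=\max\Big\{\sup_{[\bw]}|H_\bv|^2,\ \tfrac12\E\,Q(a\bv,\bw)\Big\},
\]
omitting the second term when $|\bv|=n$. Then $Q\le1$, $Q$ does not increase when $\bw$ is extended, and
\begin{equation}\label{eq:sub}
Q(\bv,\bw)\le\E\,Q(a\bv,\bw)\le2Q(\bv,\bw).
\end{equation}
Put $\tilde H_\bv=H_\bv e^{\mathrm ib\Psi(\hat\bv,\cdot)}$. It is constant when $|\bv|=n$, and
\[
\osc_{[\bw]}\tilde H_\bv\le\E\big[\osc_{[\bw]}\tilde H_{a\bv}+b\,\omega(\bv\bw)\,Q(a\bv,\bw)^{1/2}\big].
\]
Suppose that $(\bv,\bw)$ is an active corner. Then $b\,\omega(\bv'\bv\bw)\le CM2^{-|\bv'|}$ for all $\bv'$. Iterating the last estimate and using~\eqref{eq:sub},
\begin{equation}\label{eq:osc}
\osc_{[\bw]}\tilde H_{\bv'\bv}\le CM2^{-L}Q(\bv'\bv,\bw)^{1/2}\qquad\text{when }|\bv'|=L.
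\end{equation}

Fix finite $(32M^2)^{-1}$-nets of pasts and futures for $d_k$, and let $L$ be large. Truncating points of these nets, we find words $\bv^1,\bv^2,\bw^1,\bw^2$ of length $L$, from a fixed finite list, such that
\begin{equation}\label{eq:uni}
(4M)^{-1}\le b\,|D(y_1^-,y_2^-;y_1^+,y_2^+)|\le1
\end{equation}
whenever $y_\ell^-$ ends in $\bv^\ell\bv$ and $y_\ell^+\in[\bw\bw^\ell]$. All words in the list have conditional probability at least some $p>0$.

We claim that there is $\eta>0$ such that, for $\ell=1$ or $\ell=2$,
\begin{equation}\label{eq:gain}
Q(\bv,\bw\bw^\ell)\le(1-\eta)\bar Q,\qquad\text{where }\bar Q=\E_{|\bv'|=L}\,Q(\bv'\bv,\bw).
\end{equation}
If not, there are $y_\ell^+\in[\bw\bw^\ell]$ with $|H_\bv(y_\ell^+)|^2>(1-\eta)\bar Q$. At both points,
\[
\E\big[Q(\bv'\bv,\bw)-|H_{\bv'\bv}|^2\big]+\E|H_{\bv'\bv}-H_\bv|^2=\bar Q-|H_\bv|^2<\eta\bar Q .
\]
All terms on the left are nonnegative. For $\eta\ll p$ it follows that $Q(\bv^\ell\bv,\bw)\le4\bar Q$, and that $H_\ell=H_{\bv^\ell\bv}$ is within $(\eta\bar Q/p)^{1/2}$ of $H_\bv$ at both points. Hence
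\[
\frac{H_1(y_1^+)H_2(y_2^+)}{H_1(y_2^+)H_2(y_1^+)}=1+O\big((\eta/p)^{1/2}\big).
\]
By~\eqref{eq:osc}, the same ratio is $e^{-\mathrm ibD}(1+O(M2^{-L}))$. Choosing first $L$ and then $\eta$, we contradict~\eqref{eq:uni}. This proves the claim.

For each active corner select $\ell$ satisfying~\eqref{eq:gain}, and call the corner \emph{successful} for $x$ if $x^+\in[\bw\bw^\ell]$. Let $N(x)$ count the successful corners. Fix the past and reveal the future letter by letter. The positions of every $L$th active corner are stopping times at least $L$ apart, and each is successful with conditional probability at least $p$. By Proposition~\ref{prop:corners} and Chernoff's bound, $N\ge cn$ outside a set of measure $O(e^{-cn})$.

Now fix $x^+$ instead and reveal the past. We estimate $Q(\bv_i,\bw_J)$, starting with $i=0$ and $J=n$. If $(i,j)$ is a successful corner with $j\le J-L$, apply~\eqref{eq:gain} and pass to $(i+L,j)$. Otherwise apply~\eqref{eq:sub} and pass to $(i+1,J)$. Each use of~\eqref{eq:gain} skips fewer than $L$ other corners. Therefore $|H_\emptyset(x^+)|^2\le\E(1-\eta)^{N/L}$. The joint law of $(\bv_n,x^+)$ is comparable to $\nu$, so $\int|H_\emptyset|^2d\nu\le Ce^{-cn}$.
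\end{proof}

\begin{corollary}\label{cor:res}
For some $c>0$, the operator $(I-P_z)^{-1}$ on Lipschitz functions is analytic in $\Re z>-c$ apart from a simple pole at $0$. Its norm is $O(|z|^C)$ at infinity in the strip $|\Re z|<c$.
\end{corollary}

\begin{proof}
We use the standard properties of Gibbs-Markov operators. By (H4), $P_z$ is analytic near the imaginary axis. On the axis it is quasicompact and satisfies $|P^j_{\mathrm ib}\varphi|_\theta\le Cb|\varphi|_\infty+\theta^j|\varphi|_\theta$ for $b\ge1$. Also $|P_0^j\varphi|_\infty\le C\int|\varphi|\,d\nu+Ce^{-cj}|\varphi|_\theta$.

Applying the last two inequalities after Proposition~\ref{prop:L1} gives $\|P_{\mathrm ib}^j\|_b\le b^{-c}$ for $j\ge A_1\log b$. Take $j=\lceil2A_1\log b\rceil$. On a disk of fixed radius centered at $\mathrm ib$, the subharmonic function $\log\|P_z^j\|_b$ is at most $C\log b$. On the vertical diameter it is at most $-c\log b$. By the two-constants theorem, $\|P_z^j\|_b\le\frac12$ on a smaller disk of fixed radius. This gives the bound for large $|z|$.

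If $P_{\mathrm ib}\varphi=\varphi\neq0$ with $b\ne0$, then $|\varphi|$ is constant and $P_{\mathrm i\ell b}\varphi^\ell=\varphi^\ell$ for all $\ell\ge1$. This has just been excluded. At $z=0$ the eigenvalue $1$ is simple, with derivative $-\int\bar R\,d\nu\neq0$. Compactness completes the proof.
\end{proof}

\subsection{Exponential mixing for the flow}

For $V:\cM\to\mathbb C$, let $\|V\|_u$ be the least bound for $|V|$ such that
\[
|V(\pi(x,r))-V(\pi(y,r))|\le\|V\|_u\,\theta^j,\qquad0\le r\le T_{x_1}+1,
\]
whenever $x^-=y^-$ and the futures share $j\ge1$ letters. Define $\|V\|_s$ likewise, with $x^+=y^+$ and pasts sharing $j\ge0$ letters. By (H3) and~\eqref{eq:contract},
\begin{equation}\label{eq:us}
\|v\circ Z_{-t}\|_u+\|v\circ Z_t\|_s\le C\|v\|_{C^1}\qquad\text{for all }t\ge0.
\end{equation}

\begin{proposition}\label{prop:mix}
There are $k,C,c$ such that, with $G$ acting as a derivation,
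\[
\Big|\int V\,W\circ Z_t\,d\mu-\int V\,d\mu\int W\,d\mu\Big|\le Ce^{-ct}\|W\|_s\sum_{j\le k}\|G^jV\|_u .
\]
\end{proposition}

\begin{proof}
We follow the usual Laplace transform argument~\cite{D1,AGY}. Assume $\int V\,d\mu=0$. Replacing the past of $x$ by a fixed one changes $W(Z_t\pi(x,r))$ by at most $\|W\|_s\theta^j$, where $j$ is the number of laps up to time $t$. By (H4), this error is $O(e^{-ct})$ in $L^1$. So it suffices to bound
\[
\cC_V(t)=\int V\circ\pi\cdot\bar W\circ\Phi_t
\]
for functions $\bar W(x^+,r)$ with $|\bar W|\le1$.

Let $\bar V(x^+,r)$ be the conditional expectation of $V\circ\pi$. Put $V_z=\int_0^{\bar R}e^{zr}\bar V\,dr$ and $W_z=\int_0^{\bar R}e^{-zr}\bar W\,dr$. Decomposing by lap number, the Laplace transform of $\cC_V$ is
\[
\hat\cC_V(z)=J_0(z)+\Big(\int\bar R\,d\nu\Big)^{-1}\int(I-P_z)^{-1}P_zV_z\cdot W_z\,d\nu .
\]
On a strip $|\Re z|<c$, the term $J_0$ with no laps is analytic and $O(|V|_\infty)$, and $W_z$ is bounded in $L^1$. By the Gibbs property, $P_zV_z$ has Lipschitz norm at most $C(1+|z|)\|V\|_u$. The residue at $0$ vanishes by ergodicity. So by Corollary~\ref{cor:res}, $\hat\cC_V$ is analytic and $O((1+|z|)^C\|V\|_u)$ on the strip.

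Finally, $(1+\frac d{dt})^k\cC_V=\cC_{(1-G)^kV}$. Up to terms $t^je^{-t}$, the function $\cC_V$ therefore has transform $(1+z)^{-k}\hat\cC_{(1-G)^kV}(z)$. For $k$ large we can move the contour of inversion to $\Re z=-c/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Proposition~\ref{prop:mix} and~\eqref{eq:us} give the result for smooth observables. For H\"older ones, mollify at scale $e^{-c't}$ with $c'$ small.
\end{proof}

\section{Inducing for sectional-hyperbolic attractors}\label{sec:SH}

Let $\Lambda$ be a sectional-hyperbolic attractor and $d=\dim E^{cu}-1\ge1$. We use the following known facts.
\begin{itemize}
\item $G\in E^{cu}$ on $\Lambda$. Each equilibrium has a $d$-dimensional unstable manifold, and its stable manifold is tangent to $E^s\oplus\R G$ at regular points of $\Lambda$~\cite[Section~2]{Ar}.
\item The strong stable manifolds foliate a neighborhood of $\Lambda$~\cite{AM17}. Their holonomies between center-unstable disks are bi-H\"older and absolutely continuous, with positive H\"older Jacobians~\cite{BP}; see also~\cite[Section~6]{AM19}.
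\item There is a unique physical measure $\mu$~\cite{LY,Ar}, and it gives no mass to equilibria.
\end{itemize}
Let $J=\log|\det DZ_1|E^{cu}|$. By Ruelle's inequality, every invariant measure has entropy at most its integral of $J$. An ergodic measure with equality is not carried by an equilibrium, so it is a hyperbolic SRB measure~\cite{LeY} and hence equals $\mu$. Thus $\mu$ is the only equilibrium state of $-J$, and the pressure is zero.

\subsection{Hyperbolic branches}

We use a version of hyperbolic times~\cite{ABV}. For a small $\eps_*>0$, fixed in the next proof, consider the compact sets
\[
\Lambda_\varrho=\{x\in\Lambda:|G(Z_{-t}x)|\ge\varrho e^{-\eps_*t}\text{ for all }t\ge0\}.
\]
At regular points of $\Lambda$, the normal space splits as $G^\perp=N^u\oplus N^s$, where $N^u\subset E^{cu}$ and $N^s$ is the projection of $E^s$. The angle is bounded below. For $p\in\Lambda_\varrho$, let $\Sigma_p$ be the exponential image of the product of the $r$-balls in $N^u_p$ and $N^s_p$, rescaled to $B^u\times B^s$. Let $\Sigma_p(\lambda)=\{|u|,|s|<\lambda\}$.

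Call $(x,t)$ a \emph{good segment} from $p$ to $p'$ if $t\ge t_0$, $x\in\Lambda\cap\Sigma_p(\frac14)$, $Z_tx\in\Sigma_{p'}(\frac14)$ and
\[
|G(Z_{t-t'}x)|\ge\tfrac13\varrho e^{-\eps_*t'}\qquad\text{for }0\le t'\le t.
\]
Its \emph{branch} is its connected component in $\{(y,t'):y\in\Sigma_p,\ Z_{t'}y\in\Sigma_{p'}\}$.

\begin{lemma}\label{lem:branch}
Given $\varrho$, if $r$ is small and $t_0$ is large, the branches satisfy (H1)--(H3) with uniform constants. Along an unstable graph, a branch has uniformly H\"older logarithmic Jacobian in the image coordinate, and its orbits are $Ce^{-c(t-t')}$-close at time $t'$, up to a bounded time shift. Moreover each $p\in\Lambda_\varrho$ lies on an unstable graph $\gamma_p\subset\Lambda\cap\Sigma_p$.
\end{lemma}

\begin{proof}
We use Liao's rescaling by $|G|$; see~\cite{GY}. Cut the segment at points $y_0,\dots,y_n$ into steps of duration between $L$ and $2L$. Give $G(y_j)^\perp$ the norm $|\cdot|/|G(y_j)|$. The fields $v\mapsto G(y+|G(y)|v)/|G(y)|$ are uniformly smooth. So the rescaled Poincar\'e maps and flight times of the steps have uniformly bounded derivatives on a ball of fixed radius.

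Let $\lambda_j$ be the norm on $N^s$, and $m_j$ the conorm on $N^u$, of the rescaled linear part of step $j$. For $L$ large, domination and sectional expansion give
\[
16\lambda_j\le\min\{1,m_j\},\qquad m_j\ge16|G(y_j)|^2/|G(y_{j+1})|^2 .
\]
Fix $\eps_*$ with $e^{4L\eps_*}\le2$. Rescale the $j$th chart once more, by the factor
\[
r_j=C\varrho^{-1}r\max\Big\{\prod_{i<j}4\lambda_i,\ \prod_{j\le i<n}4/m_i\Big\}\le C_\varrho r\,(2^{-j}+2^{j-n}).
\]
Then $4\lambda_j\le r_{j+1}/r_j\le m_j/4$, and $r_0=r_n=C\varrho^{-1}r$ when $t_0$ is large. In the new charts each step has a linear part contracting $N^s$ and expanding $N^u$ by at least $4$. Its nonlinear part is $O(r)$ in every $C^k$, and the derivatives of its flight time are $O(r_j)$.

The Hadamard-Perron argument now applies. The boundary value problem with data $(s_0,u_n)$ has a unique solution with uniformly bounded derivatives, and the usual contraction and distortion estimates hold. Since $\sum r_j=O(r)$, the derivatives of the total and partial flight times are $O(r)$. The first derivatives of $U$ and $S$ tend to $0$ as $r\to0$ and $t_0\to\infty$, by continuity of the splitting. This proves (H1)--(H3). The solutions form an open and closed set of pairs $(y,t')$, so they form the branch.

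The same charts along the backward orbit of $p$ give $\gamma_p$. It lies in $\Lambda$ because $\Lambda$ is attracting.
\end{proof}

\subsection{Frequency of good segments}

A \emph{transverse disk} is a compact $d$-dimensional disk in $\Lambda$ that is tangent to $E^{cu}$ and transverse to $G$.

\begin{lemma}\label{lem:LD}
We have $\mu(\Lambda_\varrho)>0$ for small $\varrho$. Let $O$ be open with $\mu(\Lambda_\varrho\cap O)>0$, and let $\Delta$ be a transverse disk. For $x\in\Delta$ outside a set of volume $O(e^{-cn})$, the times $t\in[n/2,n]$ with
\[
Z_tx\in O\qquad\text{and}\qquad|G(Z_{t-t'}x)|\ge\tfrac12\varrho e^{-\eps_*t'}\text{ for }0\le t'\le t
\]
have total length at least $cn$.
\end{lemma}

\begin{proof}
We first recall the standard large deviation bound; compare~\cite{CYZ}. Thicken $\Delta$ along the flow. By domination, its part in a Bowen ball of small radius $\delta$ and length $t$ is mapped by $Z_t$ into a Lipschitz graph over $E^{cu}$ of bounded volume. So this part has volume at most $C\exp(o_\delta(1)t-\int_0^tJ\circ Z_{t'}\,dt')$. Summing over a maximal separated set gives, for continuous $\varphi$,
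\[
\limsup_{t\to\infty}\frac1t\log\int_\Delta\exp\Big(\lambda\int_0^t\varphi\circ Z_{t'}\,dt'\Big)\le P_{\rm top}(\lambda\varphi-J).
\]
Entropy is upper semicontinuous~\cite{Ne} and $-J$ has a unique equilibrium state. So the right side is $\lambda\int\varphi\,d\mu+o(\lambda)$. Hence time averages deviate from $\int\varphi\,d\mu$ by a fixed amount only on an exponentially small part of $\Delta$.

The function $\log|G|$ is uniformly Lipschitz along orbits. So if $|G(Z_{t-t'}x)|<e^{-\eps_*t'}$ with $t'\ge N$, the orbit spends a fixed proportion of $[t-t',t]$ in $V_N=\{|G|\le e^{-\eps_*N/2}\}$. Since $\mu(V_N)\to0$, the maximal ergodic theorem gives the first assertion.

The conditions in the second assertion, restricted to $t'\le N$, hold when $Z_tx$ lies in a certain open neighborhood of $\Lambda_\varrho\cap O$. By the Hardy-Littlewood maximal inequality, the times at which the remaining conditions fail have length at most a constant multiple of the time spent in $V_N$. Choose $N$ large and apply the large deviation bound to both sets.
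\end{proof}

\subsection{The Markov measure}

Let $O_p$ be the flow box $Z_{(-r,r)}\Sigma_p(\frac1{100})$. Cover $\Lambda_\varrho$ by finitely many of these, and choose one with $\mu(\Lambda_\varrho\cap O_{p_0})>0$. On each $\gamma_p$ consider the density $h_0(u)=(\frac1{10}-|u|)^+$.

For a branch $a$ from $p$ to $p'$, define $\theta_a:\operatorname{supp}h_0\subset\gamma_{p'}\to\gamma_p$ by sliding along stable leaves to $F_a(\gamma_p)$ and applying $F_a^{-1}$. Let $X_a$ be its image. The letters are the branches with $X_a\subset\{h_0>0\}$. They include the branches of all good segments starting in $\Sigma_p(\frac1{50})$. By Lemma~\ref{lem:LD}, every $p$ has a letter to $p_0$. We keep the states that can be reached from $p_0$, so the graph is strongly connected.

Branches that share a segment coincide. So for each $n$, the sets $X_a$ with $T_a\in[n,n+1)$ have uniformly bounded overlap. Their volumes are at least $e^{-Cn}$, so there are finitely many of them.

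\begin{proposition}\label{prop:model}
There is a Markov measure $\nu$, giving positive weight to every letter, that makes this a nondegenerate hyperbolic model for $(Z_t,\mu)$.
\end{proposition}

\begin{proof}
We use a coupling construction in the spirit of~\cite{Y99,Ko}. Fix $p$. For a letter $a$ from $p$, let $b_a$ be the density of $(\theta_a)_*(h_0\,du)$. Define inductively
\[
h_{n+1}=h_n-\sum_{T_a\in[n,n+1)}p_ab_a,\qquad p_a=\eta\,\frac{\inf_{X_a}h_n}{\sup b_a},
\]
where $\eta>0$ is small. By bounded overlap, $h_n/2\le h_{n+1}\le h_n$. So every $p_a$ is positive.

Let $a'$ be a branch with $T_{a'}\in[n,n+1)$, so that $X_{a'}$ has diameter at most $Ce^{-c_1n}$. Suppose that $n$ is large and that $h_0\ge e^{-c_1n/2}$ at some point of $X_{a'}$. Then $a'$ is a letter. Put $o_l=\osc_{X_{a'}}\log h_l$, so $o_0\le Ce^{-c_1n/2}$. For $T_a\in[l,l+1)$, the function $b_a/\sup b_a$, extended by zero, is uniformly H\"older in the position of the orbit at the end of $a$. By Lemma~\ref{lem:branch}, its oscillation on $X_{a'}$ is at most $Ce^{-c(n-l)}$. Since $\inf_{X_a}h_l/h_l\le1$ on $X_a$, we obtain
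\[
o_{l+1}\le(1+C\eta)o_l+C\eta e^{-c(n-l)}.
\]
Thus $o_n\le C$ if $\eta$ is small.

Consequently $h_{n+1}(x)\le(1-c\eta)h_n(x)$ whenever $h_0(x)\ge e^{-c_1n/2}$ and a good segment from $x$, with $T_a\in[n,n+1)$, ends in $\Sigma_{p_0}(\frac1{100})$. By Lemma~\ref{lem:LD}, $\int h_n\le Ce^{-cn}$. Hence
\[
h_0=\sum_ap_ab_a,\qquad\sum_ap_a=1,\qquad\sum_{T_a\ge n}p_a\le Ce^{-cn}.
\]
Let $\nu$ be the stationary Markov measure with transition probabilities $p_a$. It satisfies (H4). Iterating the first identity shows that the law of $u(\gamma_p,x^+)$ is proportional to $h_0\,du$. Almost every point of $\gamma_p$ is generic for $\mu$ by the large deviation bound, and basins are saturated by stable leaves. So the ergodic measure defined by the model is $\mu$.

Finally, the points $u(\gamma_p,x^+)$ with $x^+\in[\bw]$ are dense in an open set. Stable holonomy is a homeomorphism, so the same holds on every $\gamma\in\Gamma$. Hence the model is nondegenerate.
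\end{proof}

\section{Exponential mixing for sectional-hyperbolic attractors}\label{sec:SHmix}

\subsection{Orbits avoiding the equilibria}

The temporal distortion might vary only on orbits that come arbitrarily close to equilibria, and finite subsystems would not detect it. The next lemma, applied to level sets, rules this out.

\begin{lemma}\label{lem:cont}
Let $\Delta$ be a transverse disk and $\delta>0$. There is $\varrho>0$ such that every continuum in $\Delta$, with diameter and distance to $\partial\Delta$ at least $\delta$, contains a point whose forward orbit stays in $\{|G|\ge\varrho\}$.
\end{lemma}

\begin{proof}
Around each equilibrium choose a small box $\{|v|\le r_1,\ |u|\le h_1\}$, disjoint from $\Delta$, in adapted coordinates with $W^s_{loc}=\{u=0\}$, $W^u_{loc}=\{v=0\}$ and $u\in\R^d$. Orbits enter through the face $|v|=r_1$. We call such passages \emph{entrances}. If $h_1$ is small, then at points of $\Lambda$ in the face, $du$ is uniformly invertible on the intersection of $E^{cu}$ with the face. An orbit from $\Delta$ whose entrances all have $|u|\ge h/2$ stays in $\{|G|\ge\varrho(h)\}$. After an entrance with $|u|\le4h$ there is no other for a time $t_h$, and $t_h\to\infty$ as $h\to0$. We take $h$ small.

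We make an induction on pairs $(W,K)$ of a transverse disk and a continuum in it. The first pair is the given one. In later pairs, $W$ is a graph over $\{|u|\le4h\}$ in an entrance face, and $K$ lies over $\{2h\le|u|\le3h\}$ and meets both boundary spheres.

Take $x\in K$. If it has no later entrance with $|u|\le h$, we stop. Otherwise consider the first one, at position $u_*$. Continue the local inverse of the corresponding Poincar\'e map $W\to\R^d$ along the straight segments from $u_*$ in $\{|u|\le4h\}$. By sectional expansion, the starting point, or any entrance, at time $t$ before the end moves at most $Ce^{-ct}$ times as fast as $u$. Here $C$ is independent of $h$. So the starting point moves by less than $\delta/4$ at the first step, and by less than $h/4$ at later steps. The intermediate entrances initially have $|u|>h$, and they move slowly whenever $|u|\le h$, so they keep $|u|\ge h/2$. The orbits therefore stay away from the equilibria, and the flight time has bounded derivative along the continuation. Thus the continuation never breaks down. It gives a local diffeomorphism $\varphi:\{|u|\le4h\}\to W$ whose image has smaller diameter than $K$.

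The component of $u_*$ in $\varphi^{-1}(K)$ reaches $|u|=4h$. Otherwise it would lie in a compact, relatively open subset of $\varphi^{-1}(K)$ inside the open ball. The image of that subset would be open and closed in $K$, hence all of $K$, which is too large. So this component contains a continuum crossing $\{2h\le|u|\le3h\}$. Flowing to the entrance face gives the next pair.

Either the process stops, or the original continuum contains points whose entrances have $|u|\ge h/2$ for arbitrarily long times. In both cases compactness gives the required point.
\end{proof}

\subsection{The nonintegrable case}

\begin{proposition}\label{prop:finite}
If $d\ge2$ and $\Lambda$ is not jointly integrable, then for small rational $\varrho$ the temporal distortion function of the model in Proposition~\ref{prop:model} has finite order.
\end{proposition}

\begin{proof}
Almost every backward orbit visits infinitely often each set $\Lambda_\varrho\cap O$ of positive measure, with $\varrho$ rational and $O$ in a countable basis. By hypothesis there are two such points $x,x'$, strong unstable disks $\Delta\subset W^{cu}(x)$ and $\Delta'\subset W^{cu}(x')$, and a strong stable holonomy $H$ with $H(y)\in Z_{f(y)}\Delta'$, where $f:\Delta\to\R$ is continuous and not constant.

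Since $d\ge2$, the interior of $\Delta$ contains a two-dimensional square with $f<f_1$ on its left side and $f>f_2>f_1$ on its right side. Each level set with value in $[f_1,f_2]$ separates these sides, so it contains a continuum joining the top to the bottom. By Lemma~\ref{lem:cont}, there is a compact set $K\subset\Delta$ with
\[
f(K)\supset[f_1,f_2]
\]
whose forward orbit stays away from the equilibria. Let $\varrho$ be so small that the forward orbits of $K$ and $H(K)$ stay in $\{|G|\ge2\varrho\}$.

The backward visits of $x$ to $\Lambda_\varrho\cap O_{p_0}$ cut its orbit into good segments. Starting from a sufficiently remote visit, they define a past $x^-$ such that $\Delta$ is the image, under a single $Z_t$, of a small piece of the strong unstable disk of $x^-$. In the same way $\Delta'$ gives a past $y^-$.

All forward limit points of $K$ lie in $\Lambda_\varrho$. So after a large time $t_1$, the orbit of each $y\in K$ crosses the sections $\Sigma_p(\frac1{100})$ at bounded intervals. Choose one crossing near time $t_1$, and subsequent ones with gaps between $t_0$ and $t_0+3$. The resulting segments are good. They define a future $z^+(y)$ in a finite set of letters $\cA_0$. The orbit of $H(y)$ crosses on the same stable graph. For $t_1$ large, the initial segments from the graphs of $x^-$ and $y^-$ to the first crossing are also good. They define letters $a(y),a'(y)$ in a finite set, and they show that the states involved can be reached from $p_0$. By the description of the strong stable and unstable disks,
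\[
f(y)=\Psi(y^-a',z^+)-\Psi(x^-a,z^+)+\mathrm{const}(a,a').
\]
Hence $[f_1,f_2]$ is covered by $C|\cA_0|^n$ intervals of length $\max_{\cA_0^n}\omega$. So this maximum is at least $c|\cA_0|^{-n}$ for every $n$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:B} and~\ref{thm:C}}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\Lambda$ is not jointly integrable, apply Theorem~\ref{thm:A} with Propositions~\ref{prop:model} and~\ref{prop:finite}.

Suppose that it is jointly integrable, and take a model from Proposition~\ref{prop:model}. Then $D$ vanishes for almost all pairs of pasts, and so everywhere by continuity. Fix a past $z_p^-$ at each state and put $\varphi(x^+)=\Psi(z_p^-,x^+)$. By~\eqref{eq:roof}, there are constants $t_a\ge1$ with $\bar R=t_{x_1}+\varphi\circ\sigma-\varphi$. The points $Y(x)=\pi(x,-\varphi(x^+))$ therefore satisfy $Z_{t_{x_1}}Y(x)=Y(\sigma x)$.

These points lie on the local strong stable leaves through the strong unstable disks of the $z_p^-$. Those leaves form finitely many cross-sections, each the zero set of a H\"older function that increases at unit rate along the flow. So for some $\alpha>0$ there are functions $v_\eps\ge0$ with $\|v_\eps\|_{C^\alpha}\le C/\eps$, $\int v_\eps\,d\mu\le C\eps$, and $v_\eps(Z_rY(x))\ge1$ for $|r|\le\eps$.

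Given $\kappa>0$, choose a finite set of letters with total probability at least $e^{-\kappa}$ from each state. On its words of length $n$, the sum $\sum t_{x_j}$ takes only polynomially many values. For large $n$, some value $t\ge n$ thus has probability at least $e^{-2\kappa n}$. Exponential mixing at rate $c$ would give
\[
\eps e^{-2\kappa n}\le C\int v_\eps\;v_\eps\circ Z_t\,d\mu\le C\eps^2+C\eps^{-2}e^{-cn}.
\]
This fails for $\eps=e^{-cn/4}$, $\kappa<c/8$ and $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
As in~\cite{LMP,AMV}, the unbounded time of passage near the equilibrium contradicts integrability. Suppose that $\Lambda$ is jointly integrable and $z_*$ is linked. For a typical $x$, choose a regular point $z\in W^u(z_*)$ on the local strong stable leaf of a point of $W^{cu}(x)$. Let $H$ be the projection along strong stable leaves from a neighborhood of $z$ to $W^{cu}(x)$. It is continuous and commutes with the flow.

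Choose also a strong unstable disk $\Delta\subset W^{cu}(x)$ through a point of $W^s(z_*)$. The intersection is transverse, since $TW^s(z_*)=E^s\oplus\R G$. By the inclination lemma, $Z_t\Delta$ contains disks converging to a neighborhood $V$ of $z$ in $W^u(z_*)$. By integrability, $H$ maps each of these disks into one local strong unstable leaf. The same then holds for $V$. This is impossible, because $V$ contains an orbit segment. Now apply Theorem~\ref{thm:B}.

For the last statement, the strong stable leaves through $W^{cu}(x)$ cover a neighborhood of $x$. This neighborhood meets any dense subset of $\Lambda$, and $W^s(z_*)$ is saturated by strong stable leaves. So $z_*$ is linked.
\end{proof}

\section{ASIP for the time-$1$ map}\label{sec:ASIP}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
In both cases the hypotheses of Theorem~\ref{thm:A} hold. By Gou\"ezel~\cite[Theorem~1.2]{Go}, a bounded centered stationary sequence $(A_j)$ in $\R^N$ satisfies the stated ASIP if the covariance of
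\[
\exp\Big(\mathrm i\sum_{j=-\ell}^{0}t_j\cdot A_j\Big)\qquad\text{and}\qquad\exp\Big(\mathrm i\sum_{j=0}^{\ell}t'_j\cdot A_{n+j}\Big)
\]
is $O(\ell^Ce^{-cn})$, uniformly in $\ell\ge1$ and $|t_j|,|t_j'|\le1$. Indeed this implies condition (H) of that paper.

Take $A_j=v\circ Z_j$, and replace $v$ by its mollification at scale $\eps$. This changes the covariance by $O(\ell\eps^\alpha)$, where $\alpha$ is the H\"older exponent. The two functions now have the form $V$ and $W\circ Z_n$. By~\eqref{eq:us}, the norms $\|W\|_s$ and $\|G^jV\|_u$, $j\le k$, are $O((\ell/\eps)^C)$. Proposition~\ref{prop:mix} gives the required bound, with $\eps=e^{-c'n}$ and $c'$ small.
\end{proof}

\end{document}
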